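\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\RP}{{\mathbb{RP}}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\Rad}{{\mathcal R}}
\newcommand{\IC}{\mathrm{IC}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{The degree of an integrable body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Arnold's problem 1987-14 concerns smooth bodies in $\R^N$ whose hyperplane segments have volumes depending algebraically on the hyperplane. We prove that every boundary component of such a body is an algebraic hypersurface whose degree and class are both equal to its Euler characteristic. The body need not be convex, and the complex singularities of its boundary may be arbitrary. The proof computes the self-intersection indices of two real cycles in intersection cohomology, one on the hypersurface and one on its projective dual.
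\end{abstract}

\maketitle

\section{Introduction}

Let $W\subset\R^N$ be a compact body with $C^\infty$ boundary. An affine hyperplane divides $W$ into two segments. The body is called {\it algebraically integrable} if the volumes of these segments and the coefficients of the hyperplane satisfy a non-trivial polynomial equation.

The ball in $\R^3$ has this property by a theorem of Archimedes, and so do all ellipsoids of odd dimension. By Newton's Lemma XXVIII, no smooth plane oval has it. Arnold asked which other bodies are algebraically integrable (\cite{A}, Problems 1987-14, 1988-13 and 1990-27; see also the survey \cite{ABKVY}). Vassiliev \cite{V15} proved that there are none for even $N$. For odd $N$, Shan \cite{Sh} has recently shown that the only {\em convex} ones are ellipsoids, by a reduction to the polynomially integrable case studied in \cite{Agr} and settled in \cite{KMY}.

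For non-convex bodies the picture is different. The tubular neighbourhood of a round even-dimensional sphere in $\R^N$, $N\geq5$ odd, has a finitely valued volume function \cite{V20}. The known restrictions on general integrable bodies concern their local geometry: the inertia indices of the boundary, its complex parabolic points, and its asymptotic hyperplanes, see \cite{APLT}, \cite{Art}.

The boundary of an ellipsoid has degree $2$ and Euler characteristic $2$. The boundary of Vassiliev's tube has degree $4$ and Euler characteristic $4$. We show that this is a general law: the topology of an integrable body determines the degree of its equation.

\subsection{Main result}

Throughout, $N\geq3$ is odd and $d=N-1$.

The boundary of an algebraically integrable body is semialgebraic (\cite{V15}, Remark 1; \cite{ABKVY}, \S2.1). Hence each of its connected components $M$ is real analytic, and the Zariski closure of $M$ in $\CP^N$ is an irreducible hypersurface $X$ (\cite{BCR}, 8.1.8 and 8.4.1). Since $M$ has points with definite second fundamental form, the projective dual $Y$ of $X$ is also a hypersurface. The {\em degree} and the {\em class} of $M$ are the numbers $\deg X$ and $\deg Y$.

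\begin{theorem}
\label{main}
For every connected component $M$ of the boundary of an algebraically integrable body in $\R^N$,
\begin{equation}
\label{formula}
\deg X\;=\;\chi(M)\;=\;\deg Y .
\end{equation}
\end{theorem}

For even $N$ the middle term would be zero, in agreement with the non-existence theorems of Newton and Vassiliev. In the following corollaries $M$ is as in Theorem \ref{main}.

\begin{corollary}
\label{small}
The degree of $M$ is even. If $\chi(M)=4$, for example if $M$ is homeomorphic to a product of two even-dimensional spheres, then $X$ and $Y$ are quartics. If $\chi(M)=2$, then $M$ is an ellipsoid; this is always the case for $N=3$.
\end{corollary}

In particular we recover the ellipsoid theorem of \cite{Sh}, without using \cite{KMY}.

\begin{corollary}
\label{sing}
If $M$ is not an ellipsoid, then the singular locus of $X$ has dimension at least $(N-3)/2$.
\end{corollary}

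This gives a quantitative form to Remark 2 of \cite{V20}, where the small monodromy of the tube is attributed to its imaginary singular points. For $N\geq5$, isolated singularities never suffice.

\begin{remark} \rm
Once the boundary is known to be semialgebraic, the proof uses only that the branches of the volume function have finitely valued analytic continuations. So Theorem \ref{main} applies also to the algebroidally integrable bodies of \cite{V20}.
\end{remark}

\begin{remark} \rm
The left-hand equality in (\ref{formula}) is the main one, and it does not follow from the right-hand one. Take a thin tube around an ellipsoid of dimension $n-1$ in $\R^n\subset\R^N$, where $n$ is odd and $3\leq n<N$. Its tangent hyperplanes are $\xi(x)=\pm\sqrt{Q(\xi)}\pm\varepsilon|\xi|$ with a quadratic form $Q$, so its class and its Euler characteristic equal $4$. If the ellipsoid is not round, a transversal plane section of the tube contains a parallel curve of a non-circular ellipse, which has degree $8$. So this tube is not integrable.
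\end{remark}

\begin{remark} \rm
Theorem \ref{main} is a necessary condition and not a classification. We do not know whether (\ref{formula}) is also sufficient for integrability.
\end{remark}

\begin{remark} \rm
The classical relation between the degree, the class and the real topology of a variety is Klein's formula for plane curves, which Viro \cite{Viro} derived from a Radon transform of constructible functions. We also use a Radon transform, but apply it to a quadratic invariant, the self-intersection index.
\end{remark}

\subsection{A more precise form of Theorem \ref{main}}

Put $P=\CP^N$. Let $\check P$ be the space of hyperplanes in $P$, and $\check P_\R\simeq\RP^N$ its real part. A {\em coorientation} of a real hyperplane is a real linear form defining it, up to a positive factor. Cooriented hyperplanes form the double covering $S^N\to\check P_\R$.

Let $\tilde X$ and $\tilde Y$ be the normalizations of $X$ and $Y$, and let $\tilde Y_\R\subset\tilde Y$ be the preimage of $\check P_\R$. A hyperplane tangent to $M$ at exactly one point is cooriented by the outward normal of $M$ at this point.

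\begin{theorem}
\label{detail}
Under the assumptions of Theorem \ref{main},

$1)$ a generic real linear function has exactly $\deg Y$ critical points on $M$, all of even Morse index; in particular $\deg Y=\chi(M)$;

$2)$ generic tangent hyperplanes of $M$ are dense in $\tilde Y_\R$, and their outward coorientation extends continuously to all of $\tilde Y_\R$;

$3)$ $\deg X=\chi(M)$.
\end{theorem}

\subsection{Scheme of the proof}

The Radon transform of the intersection complex of $X$ has exactly one non-constant irreducible summand. Usually its support is all of $\check P$. For an integrable body its support is $Y$ (\S\ref{mono}). This property is symmetric in $X$ and $Y$.

For a hypersurface with this property, a Lefschetz pencil expresses the self-intersection index of a cycle as a sum of {\em equal} contributions from all tangent hyperplanes of the pencil, real or imaginary (\S\ref{radon}). So the index is the degree of the dual hypersurface times one local number, which can be found at a real point of convexity.

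Applying this to the cycle $M\subset X$ gives statement 1) (\S\ref{class}). To find the degree of $X$ we need a cycle on $Y$. The real part of $Y$ can be very singular, so we use instead the smooth manifold of pairs (a point of $M$, a real hyperplane through it). It has the same Euler characteristic as $M$ and defines a cycle on $Y$ with twisted coefficients. Statement 2), proved in \S\ref{coor}, removes the twisting, and the pencil formula then gives statement 3) (\S\ref{degree}).

\section{Radon transform and Lefschetz pencils}
\label{radon}

All sheaves have rational coefficients and all functors are derived; see \cite{KS} for the formalism. We write $H^*_A$ for cohomology with supports in a closed set $A$. The results of this section will be used both in $P$ and in $\check P$.

\subsection{Rank one sheaves}

Let $Z\subset P$ be an irreducible hypersurface whose dual $\check Z$ is also a hypersurface. By a {\em rank one sheaf on $Z$} we mean an intersection complex $K=\IC(Z,L)$, where $L$ is a local system on a dense Zariski open subset of $Z$ together with an isomorphism $L\otimes L\to\Q$. We write $s^2$ for the image of $s\otimes s$. The normalization is such that $K=L[d]$ on a dense open subset.

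The isomorphism extends uniquely to a pairing $K\otimes K\to\Q_P[2N]$. Integration over $P$ then gives a bilinear form $\langle\cdot,\cdot\rangle$ on $H^0(P,K)$. Both $K$ and its pairing are direct images of the corresponding objects on the normalization of $Z$. An oriented real $d$-dimensional submanifold $\Gamma$ of the non-singular part of the normalization, with a flat section $s$ of $L$ near it, has a Thom class $s[\Gamma]\in H^0_\Gamma(K)$. On the classes of closed submanifolds our form is the usual intersection index.

Let $I=\{(x,H)\in P\times\check P: x\in H\}$. The projections $p:I\to P$ and $q:I\to\check P$ are $\CP^d$-bundles. The {\em Radon transform} of $K$ is
$$\Rad K=q_*p^*K .$$
Its stalk at $H$ computes $H^*(H,K)$. A class $\alpha\in H^0(P,K)$ defines a class in $H^0(\check P,\Rad K)$, whose germ at $H$ is the restriction $\alpha|_H$. The pairing of $K$, followed by integration over the fibers of $q$, gives a pairing
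$$\beta:\Rad K\otimes\Rad K\to\Q_{\check P}[2].$$

We use two known theorems. By the decomposition theorem (\cite{BBD}, 6.2.5), $\Rad K$ is a direct sum of shifted irreducible perverse sheaves. By Brylinski's theorem (\cite{Br}, 3.1; see also \cite{Bei}, \S2), the functor $\Rad[d]$ and the analogous functor from $\check P$ to $P$ induce mutually inverse equivalences between the categories of perverse sheaves modulo constant ones. Therefore
\begin{equation}
\label{dec}
\Rad K\simeq\check K[-d]\oplus C ,
\end{equation}
where $\check K$ is a non-constant irreducible perverse sheaf and $C$ is a sum of shifted constant sheaves. The same construction applied to $\check K$ returns $K$. We fix a splitting (\ref{dec}).

Call $K$ {\em thin} if the support of $\check K$ is $\check Z$.

\subsection{Simple tangent hyperplanes}

Fix an algebraic Whitney stratification of $Z$ with $L$ defined on the open stratum. By biduality, a generic $H\in\check Z$ touches the open stratum at one point $z$, non-degenerately, and is transversal to all strata elsewhere. Choose a dense Zariski open set of non-singular points of $\check Z$ with this property. Shrink it so that, near its points, the cohomology sheaves of $\Rad K$ are locally constant on $\check Z$ and on its complement. The elements of this set will be called {\em simple tangent hyperplanes}.

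By the Morse lemma with parameters, near $(z,H)$ the map $q:p^{-1}(Z)\to\check P$ has the form
\begin{equation}
\label{morse}
(u,v)\mapsto(\tau,v),\qquad \tau=u_1^2+\dots+u_d^2,\qquad u,v\in\C^d ,
\end{equation}
where $\tau$ is a local equation of $\check Z$. If $A\subset\C$ is a closed ray or half-plane with vertex $0$, put
$$\Phi_A(G)=\bigl(\Gamma_{\{\tau\in A\}}G\bigr)\big|_{\tau=0}.$$
This is the functor of vanishing cycles. It kills constant complexes and does not change complexes supported on $\check Z$.

\begin{lemma}
\label{local}
Near a simple tangent hyperplane, $\Phi_{\R_+}(\Rad K)$ is a local system of rank one in degree $0$. It consists of the classes $s[\R^d]$, $s\in L_z$, where $\R^d$ is the real subspace in the coordinates $u$. Hence the support of $\check K$ is either $\check Z$ or $\check P$.

If $K$ is thin, then $\check K$ with the pairing $\beta$ is a thin rank one sheaf $\IC(\check Z,\check L)$, and the element $s[\R^d]$ of $\check L=\Phi_{\R_+}(\Rad K)$ has square $\pm s^2$.
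\end{lemma}

\noindent{\it Proof.}
The map $q$ is proper, and it is a stratified submersion at all points of the fiber over $H$ except $(z,H)$. So the stalk of $\Phi_A(\Rad K)$ is the local cohomology of $L_z[d]$ at $0\in\C^d$ with supports in $\{\sum u_j^2\in A\}$. The complement of this set in a small ball has the homotopy type of the vanishing sphere $S^{d-1}$. The sphere bounds the Lefschetz thimble lying over any ray outside $A$. Thus the local cohomology has rank one, and its integer generator is the Thom class of any $d$-manifold in $\{\sum u_j^2\in A\}$ meeting that thimble transversally at $0$. For $A=\R_+$ we can take $\R^d$. Since $\Phi_A(C)=0$, the irreducible support of $\check K$ contains $\check Z$.

Let $K$ be thin. Then $\Phi_A(\Rad K)=\check L$ for every $A$, compatibly with inclusions of the sets $A$. Two consecutive rays among $\R_+$, $i\R_+$, $-\R_+$ lie in a common half-plane. So $s[\R^d]$ and $s[i\R^d]$ define the same element of $\check L$ up to sign. Its square can therefore be computed by pairing these two classes, which lie over opposite rays. The planes $\R^d$ and $i\R^d$ meet transversally at one point, so the square is $\pm s^2$. Finally, $\check K$ is thin because its transform is $K$. \hfill$\Box$

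\begin{lemma}
\label{thimble}
Let $K$ be thin, and let $H=\{f=0\}$ be a simple tangent hyperplane touching $Z$ at $z$, where $f$ is an affine function in a chart containing $z$. Let $\Gamma\subset Z$ be a germ at $z$ of an oriented real $d$-manifold on which $\Re f$ has a non-degenerate minimum at $z$. Then $s[\Gamma]|_H$ is supported at $z$ and so defines an element of $H^0(H,K)$. This element lies in the summand $\check L_H$, and its square is $\pm s^2$.
\end{lemma}

\noindent{\it Proof.}
The pencil $\{f=t\}$ is transversal to $\check Z$ at $H$. Choose $\tau$ equal to $t$ on it, and take $A=\{\Re\tau\geq0\}$. The manifold $\Gamma$ lies over $A$ and is transversal to $i\R^d$. Hence $s[\Gamma]=\pm s[\R^d]$ in $\Phi_A(\Rad K)_H$. Our element is the image of this class under the map $\Phi_A(\Rad K)_H\to(\Rad K)_H$ forgetting the supports. By (\ref{dec}), this map is the inclusion of the summand $\check L_H$. \hfill$\Box$

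\subsection{The pencil formula}

Let $K$ be thin. Suppose that $\alpha\in H^0(P,K)$ restricts to zero on at least one hyperplane. The $C$-component of the germs $\alpha|_H$ is constant, hence zero. So for simple tangent hyperplanes these germs form a flat section $n(\alpha)$ of $\check L$. This is a special case of the correspondence between primitive cycles described in \cite{Bei}. Since $\check Z$ is irreducible, $n(\alpha)^2$ is a constant.

\begin{proposition}
\label{pencil}
In this situation, $\langle\alpha,\alpha\rangle=\deg\check Z\cdot n(\alpha)^2$.
\end{proposition}

\noindent{\it Proof.}
A generic line $\ell\subset\check P$ meets $\check Z$ transversally at $\deg\check Z$ simple tangent hyperplanes $H_j$. The map $q^{-1}(\ell)\to P$ has degree one, so
$$\langle\alpha,\alpha\rangle=\int_\ell\beta(\alpha,\alpha).$$
By (\ref{dec}), $\Rad K|_\ell$ is the sum of $C|_\ell$ and the skyscraper sheaves $\check L_{H_j}$. Write $\alpha=\alpha_C+\sum\alpha_j$ accordingly; here $\alpha_j$ is the value of $n(\alpha)$ at $H_j$.

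The class $\alpha_C$ has zero germs, so it is divisible by the class $h\in H^2(\ell)$ of a point. As $h^2=0$ and $h\alpha_j=0$, it contributes nothing to the integral. The classes $\alpha_j$ have disjoint supports, and each contributes $n(\alpha)^2$. \hfill$\Box$

\section{Monodromy action}
\label{mono}

From now on $M$ is as in Theorem \ref{main} and $K=\IC(X,\Q)$. We choose the stratification of $X$ compatible with the hyperplane at infinity $H_\infty$.

The hypersurface $X$ may be singular at points of $M$. However, the complexification of the analytic manifold $M$ is a non-singular branch of $X$, so $M$ lifts to a totally real submanifold of the non-singular part of $\tilde X$. By Whitney's condition (a), a hyperplane transversal to the strata at a point of $M$ is transversal to $M$ there. In particular, a simple tangent hyperplane touches $M$ at no more than one point.

The next argument is a sheaf version of the one in \cite{Sh}, where Vassiliev's Picard--Lefschetz obstruction is combined with the semisimplicity of monodromy.

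\begin{proposition}
\label{thin}
The sheaf $K$ is thin.
\end{proposition}

\noindent{\it Proof.}
The hyperplanes touching $M$ at points with definite second fundamental form are Zariski dense in $Y$. Choose a simple one, $H_0$, which is transversal to $\partial W$ away from its point of tangency. This is possible because distinct irreducible hypersurfaces have distinct duals. In suitable coordinates, hyperplanes near $H_0$ have equations
$$x_N=a_1x_1+\dots+a_dx_d+t .$$
On one side of $Y$ they cut from $M$ a small convex cap, whose boundary is the vanishing sphere $\delta\subset X\cap H$. The volume under the cap is, up to sign, the difference of two branches of the volume function of $W$. So its derivative with respect to $t$,
\begin{equation}
\label{period}
\pm\int_\delta x_1\,dx_2\wedge\dots\wedge dx_d ,
\end{equation}
is a non-zero function with finitely many branches.

Over the set $U$ of hyperplanes transversal to all strata, the groups $H^{-1}(H,K)=IH^{d-1}(X\cap H)$ form a local system. The homology groups $H_{d-1}(X_{\rm reg}\cap H\cap\C^N)$ also form a local system. It maps to the first one, preserving intersection indices. On both systems, a small loop around $Y$ near $H_0$ acts by the Picard--Lefschetz formula \cite{APLT}
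$$T(\gamma)=\gamma\pm(\gamma\circ\delta)\,\delta .$$

Suppose that $K$ is not thin. By Lemma \ref{local}, $\check K=\IC(\check P,V)$, where $V$ is an irreducible summand of the first local system. The operator $T$ is non-trivial on $V$. Indeed, otherwise $\check K$ would be locally constant near $H_0$, and Lemma \ref{local} excludes this. Hence the class of $\delta$ is a non-zero element of $V$, and its monodromy orbit spans $V$. Using again that $T|_V$ is non-trivial, we find a loop in $U$ carrying $\delta$ to a cycle $\delta'$ with $\delta'\circ\delta\neq0$.

Since $d-1$ is odd, $\delta\circ\delta=0$. So in the second local system
$$T^j(\delta')=\delta'\pm j\,(\delta'\circ\delta)\,\delta\qquad\mbox{for all integers } j.$$
The integrals over these cycles are pairwise different analytic continuations of (\ref{period}), a contradiction. \hfill$\Box$

\medskip
Thus $\check K=\IC(Y,\check L)$ is a thin rank one sheaf on $Y$.

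\section{The real cycle and the class}
\label{class}

Let $\alpha=[M]\in H^0(P,K)$. Multiplication by $i$ identifies the tangent bundle of $M$ with its normal bundle in $\tilde X$, so
\begin{equation}
\label{selfM}
\langle\alpha,\alpha\rangle=\pm\chi(M).
\end{equation}
Also $\alpha|_{H_\infty}=0$, so Proposition \ref{pencil} applies to $\alpha$.

We push $M$ off real hyperplanes by an imaginary vector field, as is done in the theory of lacunas \cite{ABG}. Identify a neighbourhood of the zero section in $TM$ with a neighbourhood of $M$ in $\tilde X$ by a diffeomorphism $e(x,w)=x+iw+O(|w|^2)$. Fix a small $\eta>0$. For a real linear function $\xi$ of norm one, put
$$M_\xi=\{e(x,\eta\nabla\xi(x)):x\in M\},$$
where $\nabla\xi$ is the gradient of $\xi|_M$. The manifold $M_\xi$ is isotopic to $M$ and depends continuously on $\xi$. On it we have
\begin{equation}
\label{push}
\Im\xi\geq\tfrac12\eta\,|\nabla\xi(x)|^2 .
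\end{equation}
So $M_\xi$ meets a real hyperplane $\{\xi=t\}$ only at the critical points of $\xi|_M$ with value $t$. At a Morse critical point, $\Im\xi$ has a non-degenerate minimum on $M_\xi$.

Take a simple hyperplane $\{\xi=t\}$ tangent to $M$. Lemma \ref{thimble}, with $f=-i(\xi-t)$ and $\Gamma=M_\xi$, gives $n(\alpha)^2=\pm1$. By Proposition \ref{pencil} and (\ref{selfM}),
$$|\chi(M)|=\deg Y .$$

The non-simple points of $Y$ form a variety of dimension less than $d$. So for generic real $\xi$ all points of $Y$ of the form $\{\xi=t\}$ are simple, and $\xi|_M$ is a Morse function with distinct critical values. It has at least $|\chi(M)|$ critical points. On the other hand, the projective line formed by $H_\infty$ and the hyperplanes $\{\xi=t\}$ does not lie in $Y$; otherwise $Y$ would be a cone with vertex $H_\infty$ and $X$ would lie at infinity. So this line meets $Y$ in at most $\deg Y$ points.

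Therefore there are exactly $\deg Y=|\chi(M)|$ critical points. Their indices all have the same parity, and the minimum has index $0$. This proves statement 1) of Theorem \ref{detail}.

The count also shows that $H_\infty\notin Y$. Projection from $H_\infty$ thus defines a finite map $\tilde Y\to\CP^d$, whose fiber over a generic real point consists of simple hyperplanes tangent to $M$. A finite surjective map from an irreducible variety to a manifold is open. Hence such hyperplanes are dense in $\tilde Y_\R$, which is the first part of statement 2).

\section{Coorientation of the dual hypersurface}
\label{coor}

A hyperplane can touch $M$ at two points with opposite outward normals, so the outward coorientation need not be continuous on $Y$. We show that such tangencies always belong to different local branches of $Y$.

Take a point $y_0\in\tilde Y_\R$ over a hyperplane $H_0=\{\xi_0=t_0\}$, $|\xi_0|=1$. The critical set of $\xi_0|_M$ is the disjoint union of two compact sets, on which the outward normal equals $\xi_0$ and $-\xi_0$ respectively. Choose small disjoint closed neighbourhoods $U_+$ and $U_-$ of these sets in $\tilde X$.

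By (\ref{push}) and compactness, there is an open ball $B\subset\check P$ around $H_0$ such that
$$M_\xi\cap H\subset U_+\cup U_-$$
for all $H\in B$ and all real unit $\xi$ in a fixed connected neighbourhood of $\xi_0$. Here and below, hyperplanes are identified with their preimages in $\tilde X$. Shrink $B$ so that its real points have the form $\{\xi=t\}$ with $\xi$ in this neighbourhood. All these manifolds $M_\xi$ are isotopic inside the closed set
$$F=U_+\cup U_-\cup\Bigl(\tilde X\setminus\bigcup_{H\in B}H\Bigr),$$
so they define the same class in $H^0_F(K)$.

The preimage of $F$ in $\{(x,H)\in\tilde X\times B:x\in H\}$ is the disjoint union of the preimages of $U_+$ and $U_-$. The pull-back of our class therefore splits into two parts
$$\alpha_+,\ \alpha_-\in H^0(B,\Rad K).$$
The germ of $\alpha_+$ at a real hyperplane $H=\{\xi=t\}$ in $B$ can be computed from $M_\xi$. By (\ref{push}) and Lemma \ref{thimble}, this germ is

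-- zero if $H$ does not touch $M$ at a point of $U_+$;

-- non-zero if $H$ is simple and touches $M$ at a point of $U_+$.

\noindent
Since some germs vanish, the $C$-component of all germs of $\alpha_+$ is zero. So they form a flat section of $\check L$ over the simple points of $Y\cap B$.

Let $O$ be a connected open neighbourhood of $y_0$ in $\tilde Y$ lying over $B$. As $\tilde Y$ is normal, the set of simple points of $O$ is connected. Our flat section vanishes on it either everywhere or nowhere. Consequently the simple hyperplanes in $O$ tangent to $M$ either all touch it in $U_+$, or all touch it in $U_-$. In other words, their outward coorientation is constant in a trivialization of $S^N\to\check P_\R$ near $H_0$.

These hyperplanes are dense in $\tilde Y_\R$, and $y_0$ was arbitrary. This proves statement 2) of Theorem \ref{detail}. \hfill$\Box$

\section{The incidence cycle and the degree}
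\label{degree}

\subsection{A cycle on the dual hypersurface}

Call a point $x_0\in M$ {\em outer} if the second fundamental form of $M$ is definite at $x_0$ and the tangent hyperplane meets $M$ only at $x_0$. Outer points form a non-empty open subset of $M$.

\begin{proposition}
\label{cycle}
There is a class $y\in H^0_{\check P_\R}(\check P,\check K)$ with the following properties.

$1)$ $\langle y,y\rangle=\pm\chi(M)$.

$2)$ Near a simple hyperplane touching $M$ at an outer point, $y=s[Y\cap\check P_\R]$, where $s^2=\pm1$.
\end{proposition}

\noindent{\it Proof.}
Let $S$ be the sign local system of the covering $S^N\to\check P_\R$, extended to a tubular neighbourhood of $\check P_\R$ in $\check P$. Then $S\otimes S=\Q$. Since $N$ is odd, $\check P_\R$ and its normal bundle are orientable, and $H^*(\RP^N;S)=0$. By the Thom isomorphism,
\begin{equation}
\label{acyclic}
H^*_{\check P_\R}(C\otimes S)=0 .
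\end{equation}

Consider the real incidence manifold
$$J=\{(x,H)\in M\times\check P_\R:x\in H\}.$$
It is an $\RP^d$-bundle over $M$. As $d$ is even, $\chi(J)=\chi(M)$. It is also the transversal zero set, in the orientable manifold $M\times\check P_\R$, of a section of the real line bundle associated with $S$. So its orientation system is $q^*S$.

The manifold $J$ has dimension $2d$. It is totally real in the non-singular part of the variety $\{(x,H)\in\tilde X\times\check P:x\in H\}$, which has complex dimension $2d$. Its Thom class is therefore an element
$$\theta\in H^d_{\check P_\R}(\Rad K\otimes S),\qquad\mbox{and}\qquad
\int_{\check P}\beta(\theta,\theta)=\pm\chi(J)=\pm\chi(M).$$
By (\ref{dec}) and (\ref{acyclic}), $\theta$ belongs to $H^0_{\check P_\R}(\check K\otimes S)$.

This group and its pairing can be computed on $\tilde Y$, with supports in $\tilde Y_\R$. By statement 2) of Theorem \ref{detail}, the pull-back of $S$ has a section $\sigma$ with $\sigma^2=1$ over $\tilde Y_\R$, and hence over a neighbourhood of it. Put $y=\sigma\theta$. This class has untwisted coefficients and the same self-intersection index as $\theta$. This proves 1).

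Let a simple hyperplane $H_0$ touch $M$ at an outer point. The coordinates (\ref{morse}) can then be chosen real. Over a small neighbourhood of $H_0$, the whole of $J$ lies in this coordinate chart and coincides with $\{u\in\R^d,\ v\in\R^d\}$. In particular it lies over $\{\tau\in\R_+\}$. The $\check K$-component of its Thom class is obtained by applying $\Phi_{\R_+}$. It equals $s[\{v\in\R^d\}]$, where $s\in\check L$ is the class of the plane $\{u\in\R^d\}$. Lemma \ref{local} gives $s^2=\pm1$, and multiplication by $\sigma$ changes at most the sign of $s$. \hfill$\Box$

\subsection{Restriction to real hyperplanes}

A real point $x\in P$ defines a real hyperplane $\Pi_x\subset\check P$. The class $y|_{\Pi_x}$ has supports in the compact set $Y\cap\check P_\R\cap\Pi_x$. So it has a well-defined component on each open and closed subset $E$ of this set.

\begin{lemma}
\label{rest}
If $\Pi_x$ is transversal to the strata of $Y$ at all points of $E$, then the $E$-component of $y|_{\Pi_x}$ is zero.
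\end{lemma}

\noindent{\it Proof.}
Let $\iota:\Pi_x\to\check P$ be the inclusion and $c\in H^2_{\Pi_x}(\check P;\Q)$ the Thom class. Multiplication by $c$ is the natural morphism $\iota^*\check K\to\iota^!\check K[2]$. By transversality it is an isomorphism near $E$ (\cite{KS}, Proposition 5.4.13). So it suffices to show that $y\cup c=0$ in $H^2_{\check P_\R\cap\Pi_x}(\check K)$.

The class $y$ has supports in $\check P_\R$, so this product depends only on the restriction of $c$ to $\check P_\R$. That restriction lies in
$$H^2_{\RP^{N-1}}(\RP^N;\Q)=H^2(\RP^N,\R^N;\Q)=0 .$$
This proves the lemma. \hfill$\Box$

\subsection{End of the proof of Theorem \ref{detail}}

For generic real $x$, the hyperplane $\Pi_x$ is transversal to all strata, so $y|_{\Pi_x}=0$ by Lemma \ref{rest}. Thus Proposition \ref{pencil} applies to the class $y$ and the thin sheaf $\check K$ on $Y$. The dual of $Y$ is $X$, and we obtain
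\begin{equation}
\label{last}
\pm\chi(M)=\langle y,y\rangle=\deg X\cdot n(y)^2 .
\end{equation}

It remains to find $n(y)^2$. Outer points are Zariski dense in $X$. Choose one, $x_0$, such that its tangent hyperplane $H_0$ is simple for $X$, and $\Pi_{x_0}$ is a simple tangent hyperplane of $Y$. By biduality, $\Pi_{x_0}$ touches $Y$ at $H_0$.

Near $H_0$, the set $\Gamma=Y\cap\check P_\R$ is the dual of a piece of $M$ with definite second fundamental form. So a real affine equation of $\Pi_{x_0}$, taken with a suitable sign, has a non-degenerate minimum on $\Gamma$ at $H_0$. In particular $H_0$ is an isolated point of $Y\cap\check P_\R\cap\Pi_{x_0}$. By Lemma \ref{rest}, the remaining part of this set contributes nothing to $y|_{\Pi_{x_0}}$. By Proposition \ref{cycle}, the contribution of $H_0$ is $s[\Gamma]|_{\Pi_{x_0}}$ with $s^2=\pm1$.

Lemma \ref{thimble} now gives $n(y)^2=\pm1$. Since $\chi(M)>0$, formula (\ref{last}) becomes $\deg X=\chi(M)$. Theorems \ref{detail} and \ref{main} are proved. \hfill$\Box$

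\section{Proofs of the corollaries}

\noindent{\it Proof of Corollary \ref{small}.}
The manifold $M$ bounds a compact domain of odd dimension, so $\chi(M)$ is twice the Euler characteristic of that domain. Hence the degree is even. The cases $\chi(M)=4$ and $\chi(M)=2$ follow from (\ref{formula}), because a closed hypersurface in $\R^N$ lying on a quadric is an ellipsoid. A closed connected orientable surface with $\chi>0$ has $\chi=2$. \hfill$\Box$

\medskip
\noindent{\it Proof of Corollary \ref{sing}.}
Let $D=\deg X=\deg Y$, so that $D>2$, and put $j=d/2+1$. Consider the conormal variety of $X$ in $P\times\check P$. Let $\mu$ be the number of its points satisfying $d-j$ generic linear conditions in $P$ and $j$ generic linear conditions in $\check P$.

Suppose that the singular locus of $X$ is empty or has dimension less than $d-j=(N-3)/2$. Then it is avoided by a generic subspace of codimension $d-j$. On the section of $X$ by this subspace, the Gauss map is given by forms of degree $D-1$ without common zeros. Hence $\mu=D(D-1)^j$.

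The same variety is the conormal variety of $Y$. So $\mu$ also counts certain isolated solutions, in a projective space of dimension $N-j$, of one equation of degree $D$ and $d-j$ equations of degree $D-1$. By B\'ezout's theorem, $\mu\leq D(D-1)^{d-j}$. This is impossible, since $j>d-j$ and $D>2$. \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{Agr} M.~Agranovsky, {\it On polynomially integrable domains in Euclidean spaces}, arXiv:1701.05551.

\bibitem{ABKVY} M.~Agranovsky, J.~Boman, A.~Koldobsky, V.~Vassiliev, V.~Yaskin, {\it Algebraically integrable bodies and related properties of the Radon transform}, arXiv:2212.07510.

\bibitem{A} V.I.~Arnold, {\it Arnold's Problems}, Springer and Phasis, 2004.

\bibitem{Art} N.M.~Artemov, {\it Ramification of the volume function close to asymptotic hyperplanes. Monodromy of boundary singularities}, arXiv:2610.05082.

\bibitem{ABG} M.F.~Atiyah, R.~Bott, L.~G{\aa}rding, {\it Lacunas for hyperbolic differential operators with constant coefficients I}, Acta Math. 124 (1970), 109--189.

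\bibitem{Bei} A.~Beilinson, {\it A remark on primitive cycles and Fourier--Radon transform}, arXiv:1011.2446.

\bibitem{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne, {\it Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{BCR} J.~Bochnak, M.~Coste, M.-F.~Roy, {\it Real Algebraic Geometry}, Springer, 1998.

\bibitem{Br} J.-L.~Brylinski, {\it Transformations canoniques, dualit\'e projective, th\'eorie de Lefschetz, transformations de Fourier et sommes trigonom\'etriques}, Ast\'erisque 140--141 (1986), 3--134.

\bibitem{KS} M.~Kashiwara, P.~Schapira, {\it Sheaves on Manifolds}, Springer, 1990.

\bibitem{KMY} A.~Koldobsky, A.~Merkurjev, V.~Yaskin, {\it On polynomially integrable convex bodies}, Adv. Math. 320 (2017), 876--886.

\bibitem{Sh} J.~Shan, {\it Algebraically integrable smooth convex bodies}, arXiv:2610.19660.

\bibitem{APLT} V.A.~Vassiliev, {\it Applied Picard--Lefschetz Theory}, Amer. Math. Soc., 2002.

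\bibitem{V15} V.A.~Vassiliev, {\it Newton's lemma XXVIII on integrable ovals in higher dimensions and reflection groups}, Bull. Lond. Math. Soc. 47 (2015), 290--300.

\bibitem{V20} V.A.~Vassiliev, {\it Integrable bodies in odd-dimensional spaces}, arXiv:2003.04665; published as {\it Algebroidally integrable bodies}, Arnold Math. J. 6 (2020), 291--309.

\bibitem{Viro} O.Ya.~Viro, {\it Some integral calculus based on Euler characteristic}, in: Topology and Geometry --- Rohlin Seminar, Lecture Notes in Math. 1346, Springer, 1988, 127--138.

\end{thebibliography}

\end{document}
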